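\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Cohomology rings, zero divisors, and torus quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\qed{\ QED }

\begin{document}
\maketitle

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

This paper answers the cohomological rigidity problem of Masuda and Suh
\cite{MS} in the negative. The problem asks whether two smooth complete
toric varieties with isomorphic integral cohomology rings must be
homeomorphic, or even diffeomorphic. It was also posed for the quasitoric
manifolds of Davis and Januszkiewicz \cite{DJ}. One reason to expect a
positive answer was Masuda's theorem that such a variety is determined by
its equivariant cohomology algebra \cite{Masuda}.

The answer is known to be positive for several large classes. These include
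generalized Bott manifolds with two stages \cite{CMS}, quasitoric
6-manifolds over Pogorelov polytopes \cite{BEMPP}, and quasitoric
6-manifolds over the cube \cite{Hasui}. Choi, Hwang and Jang proved rigidity
for all Bott manifolds \cite{CHJ}, which are the quotients of $(S^3)^n$ by
triangular free actions of $(S^1)^n$. On the negative side, Kuroki and Suh
found two $\C\P^1$-bundles over $\C\P^3$ with the same cohomology ring and
different homotopy types \cite{KS}. Their examples involve a vector bundle
which is not a sum of line bundles, and so they leave the toric problem open.

We show that rigidity fails as soon as one drops the word ``triangular''.
For every $n\geq 4$, there are $2^{n-3}$ quotients $(S^3)^n/(S^1)^n$ with the
same cohomology ring and Pontryagin classes, no two of them homotopy
equivalent. They are quasitoric manifolds over the cube, and they have
nonnegative sectional curvature. By Hasui's theorem, real dimension 8 is the
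lowest possible for such quotients. We then find the same number of smooth
projective toric varieties of complex dimension $n$, whose Chern classes
agree as well. Finally, the number of homotopy types of quasitoric
8-manifolds with a given cohomology ring is unbounded.

The account of earlier work above runs through 2025. A counterexample among
toric varieties may have been announced since then. I have not been able to
check this, and no such work is used here. Besides the existence of a
counterexample, the statements to compare with any such announcement are the
examples over the cube, the exponential count, and the unboundedness in
dimension 8.

The method comes from Totaro's paper on Grove's question \cite{Totaro}.
Totaro varies a free torus action on a fixed manifold, and studies each
quotient through the linear system of quadrics given by the relations in
$H^4$. In particular, he uses a rational curve of pairs of classes
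$x,y\in H^2$ with $xy=0$. We look at such a curve on one of his 6-manifolds.
Some of its points come from disjoint submanifolds. The new observation is
that another point does not, by Rokhlin's theorem. At that point we get two
\emph{split} rank 2 bundles with equal Chern classes which are not
isomorphic. The obstruction is a form of the $\alpha$-invariant of Atiyah and
Rees \cite{AR}, which is also what Kuroki and Suh use. Ishida showed that
there are no such pairs of split bundles over a Bott manifold \cite{Ishida}.

Section \ref{questions} lists the cases of the problem that we do not settle.

\section{Counterexamples to cohomological rigidity among nonnegatively
curved manifolds}

Our first result is:

\begin{theorem}
\label{cube}
For every $n\geq 4$, there are $2^{n-3}$ free isometric actions of $(S^1)^n$
on $(S^3)^n$ with the following properties. The quotient manifolds have
isomorphic integral cohomology rings, by isomorphisms which preserve the
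Pontryagin classes. No two of the quotients are homotopy equivalent.
\end{theorem}

The quotients have nonnegative curvature by O'Neill's formula \cite{ONeill}.
They are quasitoric manifolds over the $n$-cube, under the action of
$(S^1)^{2n}/(S^1)^n$. The theorem is false for $n=3$, because quasitoric
manifolds over the 3-cube with isomorphic cohomology rings are homeomorphic
\cite{Hasui}.

We begin with two lemmas, which will serve in the later sections too.
For $u\in H^2(X,\Z)$, let $L_u$ be the complex line bundle with first Chern
class $u$. Call a pair $(u,v)$ \emph{disjoint} if $L_u\oplus L_v$ has a
nowhere vanishing continuous section. This property is preserved by pulling
back along any continuous map. It does not depend on the order or the signs
of $u$ and $v$, since $L_{-u}\cong L_u$ as real bundles. A disjoint pair has
$uv=0$, but the converse can fail. On a closed oriented 6-manifold, we regard
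classes in $H^6$ as numbers.

\begin{lemma}
\label{rokhlin}
Let $(x,y)$ be a disjoint pair on a closed oriented smooth $6$-manifold $B$.
If $x+y$ reduces to $w_2(B)$ modulo $2$, then
$$x^3\equiv p_1(B)\,x \pmod{48}.$$
\end{lemma}

{\bf Proof. }Let $(\sigma,\tau)$ be a nowhere vanishing section of
$L_x\oplus L_y$. After a small perturbation, it is smooth and $\sigma$ is
transverse to zero. The zero set $D$ of $\sigma$ is a closed oriented
4-manifold, dual to $x$, with normal bundle $L_x|_D$. The section $\tau$
trivializes $L_y$ over $D$. Therefore
$$w_2(D)=(w_2(B)+x)|_D=y|_D=0 \pmod 2,$$
and $D$ is spin. Also $p_1(D)=(p_1(B)-x^2)|_D$, so the signature of $D$ is
$(p_1(B)x-x^3)/3$. By Rokhlin's theorem \cite{Rokhlin}, the signature of a
closed smooth spin 4-manifold is divisible by 16. \qed

\medskip

For a space $X$, let $K(X)$ be the kernel of the product map
$S^2H^2(X,\Q)\to H^4(X,\Q)$. This is the linear system of quadrics of $X$.
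A linear form $\xi$ on $H^2(X,\Q)$ gives a derivative
$$\partial_\xi\colon S^2H^2(X,\Q)\to H^2(X,\Q),\qquad
\partial_\xi(uv)=\xi(u)v+\xi(v)u.$$

Let $B$ be a closed oriented smooth 6-manifold whose integral cohomology is
torsion-free and generated by $H^2$. Let $x,y\in H^2(B,\Z)$, and put $t=x+y$.
We say that $(B,x,y)$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(a)] We have $xy=0$, $t^2\neq 0$, and $t\equiv w_2(B)\pmod 2$.
\item[(b)] The number $x^3$ is even, and $x^3-p_1(B)x\equiv 24\pmod{48}$.
\item[(c)] Every automorphism of the graded ring $H^*(B,\Z)$ acts on $H^2$
as $\pm 1$.
\item[(d)] For every nonzero linear form $\xi$ on $H^2(B,\Q)$, the space
$\partial_\xi K(B)$ has dimension at least 2.
\end{itemize}

Given an admissible triple and $k\geq 1$, put $m_j=2j-1$ for $1\leq j\leq k$.
For each subset $I$ of $\{1,\ldots,k\}$, define rank 2 bundles on $B$ by
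$$E_j=\begin{cases} L_{m_jx}\oplus L_{m_jy} & \text{if } j\in I,\\
L_0\oplus L_{m_jt} & \text{if } j\notin I.\end{cases}$$
Let $X_I$ be the fiber product over $B$ of the bundles of lines
$\P(E_1),\ldots,\P(E_k)$. Let $h_j$ be the first Chern class of the
tautological line subbundle of $E_j$ on $X_I$. In both cases we have
$c_1(E_j)=m_jt$ and $c_2(E_j)=0$. So the cohomology ring of $X_I$ is
$$R=H^*(B,\Z)[h_1,\ldots,h_k]\big/\big(h_j(h_j-m_jt),\ 1\leq j\leq k\big),$$
whatever $I$ is. Put $g_j=2h_j-m_jt$. The tangent bundle along the fibers of
$X_I\to B$ is the sum of the line bundles $L_{-g_j}$. Hence the Pontryagin
classes of $X_I$, viewed in $R$, do not depend on $I$. The same holds for the
Chern classes when $B$ is a complex manifold.

\begin{lemma}
\label{criterion}
Let $(B,x,y)$ be admissible.
\begin{itemize}
\item[(1)] The pair $(h_j,h_j-m_jt)$ is disjoint on $X_I$ if and only if
$j\notin I$.
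\item[(2)] Every graded automorphism of $R$ takes each pair
$(h_j,h_j-m_jt)$ to itself, up to order and signs.
\item[(3)] If $I\neq J$, then $X_I$ and $X_J$ are not homotopy equivalent.
\end{itemize}
\end{lemma}

{\bf Proof. }(1) Write $m=m_j$. If $j\notin I$, the inclusion of $L_{h_j}$ in
$L_0\oplus L_{mt}$ is a nowhere vanishing section of
$L_{-h_j}\oplus L_{mt-h_j}$. So the pair is disjoint.

Suppose that $j\in I$. Choosing one summand in each of $E_1,\ldots,E_k$
gives a section $B\to X_I$. We choose $L_{mx}$ in $E_j$. Then our pair pulls
back to $(mx,-my)$, and it is enough to show that $(mx,my)$ is not disjoint
on $B$. Since $m$ is odd, $mx+my\equiv w_2(B)\pmod 2$, and $m^3-m$ is
divisible by 24. By (b),
$$(mx)^3-p_1(B)\,mx=m\big(x^3-p_1(B)x\big)+(m^3-m)x^3\equiv 24\pmod{48}.$$
Lemma \ref{rokhlin} shows that $(mx,my)$ is not disjoint.

(2) Let $V=H^2(B,\Q)$ and $X=X_I$. Then
$$H^2(X,\Q)=V\oplus \Q g_1\oplus\cdots\oplus\Q g_k.$$
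The space $H^4(X,\Q)$ is the direct sum of $H^4(B,\Q)$, the spaces $Vg_j$,
and the lines $\Q g_ig_j$ with $i<j$. It follows that $K(X)$ is spanned by
$K(B)$ and the $k$ quadrics $g_j^2-m_j^2t^2$.

Let $\xi$ be a linear form on $H^2(X,\Q)$. If $\xi$ is not zero on $V$, then
$\partial_\xi K(X)$ has dimension at least 2, by (d). If $\xi$ is zero on
$V$, then $\partial_\xi K(X)$ is spanned by those $g_j$ with $\xi(g_j)\neq 0$.
So $\partial_\xi K(X)$ is a line exactly when $\xi$ vanishes on $V$ and on
all but one of the $g_j$. Thus $V$ is the common kernel of the forms $\xi$
for which $\partial_\xi K(X)$ is a line, and the lines that occur are
$\Q g_1,\ldots,\Q g_k$.

This description uses only the ring structure. Hence an automorphism
$\varphi$ of $R$ preserves $V$ and permutes the lines $\Q g_j$. It therefore
preserves $H^2(B,\Z)=V\cap H^2(X,\Z)$, and so it restricts to an automorphism
of $H^*(B,\Z)$. By (c), $\varphi(t)=\pm t$.

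Write $\varphi(g_j)=c_jg_{\pi(j)}$, with $c_j\in\Q$ and $\pi$ a permutation.
The classes $h_j$ form a basis of $H^2(X,\Z)/H^2(B,\Z)$, and $g_j=2h_j$ in
this quotient. So $c_j=\pm 1$. Applying $\varphi$ to $g_j^2=m_j^2t^2$ gives
$m_{\pi(j)}^2t^2=m_j^2t^2$. Since $t^2\neq 0$, we get $\pi(j)=j$. Thus
$\varphi(g_j)=\pm g_j$. The two classes in our pair are
$(g_j\pm m_jt)/2$, and (2) follows.

(3) By symmetry, we can assume that some $j$ lies in $I$ but not in $J$.
A homotopy equivalence $X_I\to X_J$ induces an automorphism of $R$. By (1),
the pair $(h_j,h_j-m_jt)$ is disjoint on $X_J$. By (2), its pullback is the
same pair on $X_I$, up to order and signs. So that pair is disjoint on $X_I$,
contradicting (1). \qed

\medskip

{\bf Proof of Theorem \ref{cube}. }Let $M$ be the quotient of
$(S^3)^3\subset(\C^2)^3$ by the action of $(S^1)^3$ under which
$(\lambda_1,\lambda_2,\lambda_3)$ sends $((u_1,v_1),(u_2,v_2),(u_3,v_3))$ to
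$$\big((\lambda_1u_1,\lambda_1v_1),\
(\lambda_2u_2,\lambda_1^{-3}\lambda_2\lambda_3v_2),\
(\lambda_3u_3,\lambda_1^{-2}\lambda_2^2\lambda_3v_3)\big).$$
This is the case $b_1=-3$, $c_1=-2$ of the family in section 1 of
\cite{Totaro}. It is shown there that the action is free, and that
$$H^*(M,\Z)=\Z[x_1,x_2,x_3]/\big(x_1^2,\ x_2(-3x_1+x_2+x_3),\
x_3(-2x_1+2x_2+x_3)\big).$$
We use the basis $s=x_1$, $a=x_2$, $b=-3x_1+x_2+x_3$ of $H^2(M,\Z)$. Then
$$H^*(M,\Z)=\Z[s,a,b]/(s^2,\ ab,\ a^2-b^2-2sa-4sb).$$
The group $H^6$ is generated by $sa^2$, and we orient $M$ so that $sa^2=1$.
The relations give
$$sa^2=sb^2=1,\qquad a^3=2,\qquad b^3=-4.$$
All other cubic monomials in $s,a,b$ are zero.

The tangent bundle of $M$ is stably the sum of the line bundles associated
to the six coordinates $u_i,v_i$. Their first Chern classes are
$$s,\quad s,\quad a,\quad b,\quad b-a+3s,\quad a+b+s.$$
Summing these classes, and then their squares, we find
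$$w_2(M)=a+b,\qquad p_1(M)=3a^2+3b^2-4sa+8sb.$$
In particular, $p_1(M)a=2$ and $p_1(M)b=-4$.

The linear system $K(M)$ contains a rational curve of reducible quadrics.
Namely, for $[p,q]\in\P^1(\Q)$, the product
$$\Big(pa+qb+\frac{pq(4p-2q)}{p^2+q^2}\,s\Big)
\Big(-qa+pb+\frac{pq(2p+4q)}{p^2+q^2}\,s\Big)$$
is zero in $H^4(M,\Q)$. The points $[1,0]$ and $[1,1]$ give the relations
coming from the second and third spheres, and those pairs are disjoint. We
take the point $[1,2]$, that is,
$$x=a+2b,\qquad y=-2a+b+4s.$$
Let us check that $(M,x,y)$ is admissible.

For (a), we have $xy=-2(a^2-b^2-2sa-4sb)-3ab=0$. The class $t=-a+3b+4s$
reduces to $w_2(M)$. Also $st^2=10$, so $t^2\neq 0$.

For (b), we have $x^3=2-32=-30$ and $p_1(M)x=2-8=-6$. The difference is $-24$.

For (c), note that $s(pa+qb+rs)^2=p^2+q^2$. So the only classes in $H^2$ with
square zero are the multiples of $s$. After multiplying an automorphism
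$\varphi$ by $-1$ on $H^2$ if necessary, we have $\varphi(s)=s$. The form
$p^2+q^2$ on $H^2(M,\Z)/\Z s$ is definite. Hence $\varphi$ is the identity on
$H^6$, and it acts on $a$ and $b$ modulo $s$ by a signed permutation. So
$\varphi(a)$ and $\varphi(b)$ are $\pm a+rs$ and $\pm b+r's$ in some order.
Their product $\pm r'sa\pm rsb$ must be zero, which forces $r=r'=0$. Since
$\varphi$ preserves $a^3=2$ and $b^3=-4$, it is the identity.

For (d), let $\xi$ take the values $\sigma,\alpha,\beta$ on $s,a,b$. Up to
nonzero factors, the derivatives of the three relations are
$$\sigma s,\qquad \beta a+\alpha b,\qquad
(\alpha-\sigma)a-(\beta+2\sigma)b-(\alpha+2\beta)s.$$
If $\sigma\neq 0$ and $(\alpha,\beta)\neq(0,0)$, the first two are
independent. If $\sigma\neq 0$ and $\alpha=\beta=0$, the first and third are
independent. If $\sigma=0$, then $\alpha^2+\beta^2\neq 0$, and the last two
are independent.

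We now apply Lemma \ref{criterion} with $k=n-3$. It gives $2^{n-3}$ manifolds
$X_I$ with the same cohomology ring and Pontryagin classes, no two of them
homotopy equivalent. It remains to write them as quotients of $(S^3)^n$.
Every line bundle on $M$ is associated to a character of $(S^1)^3$. Let
$\chi_j$ and $\chi_j'$ be the characters of the two summands of $E_j$. Let
$(\lambda,\mu)\in(S^1)^3\times(S^1)^k$ act on $(S^3)^3\times(S^3)^k$ by the
given action on $(S^3)^3$, and on the $j$th of the remaining spheres by
$$(u,v)\mapsto\big(\mu_j\chi_j(\lambda)u,\ \mu_j\chi_j'(\lambda)v\big).$$
This action is free and isometric, and its quotient is $X_I$. \qed

\section{Counterexamples to cohomological rigidity among projective toric
varieties}

The same construction works in algebraic geometry, once we have a suitable
base.

\begin{theorem}
\label{toric}
For every $n\geq 4$, there are $2^{n-3}$ smooth projective toric varieties of
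complex dimension $n$ and Picard number $n+1$ with the following properties.
Their integral cohomology rings are isomorphic, by isomorphisms which preserve
all Chern classes and take some ample class to an ample class. No two of the
varieties are homotopy equivalent.
\end{theorem}

An ample class is represented by a torus-invariant K\"ahler form. So the
theorem also shows that a symplectic toric manifold is not determined by its
cohomology ring together with the class of its symplectic form. This answers
the symplectic version of the problem, studied by Pabiniak and Tolman
\cite{PT}.

{\bf Proof. }We need an admissible triple whose base is a projective toric
3-fold. The manifold $M$ above is a bundle over $S^2$ with fiber
$\C\P^2\#\C\P^2$. We replace that fiber by the blow-up of $\P^2$ at two
points. Precisely, let $N$ be the toric 3-fold with rays
\begin{gather*}
\rho_1=(1,0,0),\quad \rho_2=(1,1,0),\quad \rho_3=(0,1,0),\quad
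\rho_4=(-1,0,0),\quad \rho_5=(0,-1,0),\\
\rho_+=(0,0,1),\quad \rho_-=(-16,-29,-1).
\end{gather*}
The maximal cones are spanned by $\rho_i,\rho_{i+1},\rho_\pm$, with indices
taken modulo 5. Omitting $\rho_1=\rho_5+\rho_2$ and $\rho_3=\rho_2+\rho_4$
gives the fan of a $\P^2$-bundle over $\P^1$. So $N$ is the blow-up of that
bundle along two invariant sections, and $N$ is smooth and projective.

Let $D_i$ be the divisor class of $\rho_i$, and let $s$ be the common class
of $\rho_+$ and $\rho_-$. By the Danilov--Jurkiewicz theorem (\cite{CLS},
chapter 12), $H^*(N,\Z)$ is generated by these classes, subject to the
relations
$$s^2=0,\qquad D_iD_{i+2}=0,\qquad D_1+D_2-D_4=16s,\qquad D_2+D_3-D_5=29s.$$
The total Chern class of $N$ is $(1+s)^2\prod(1+D_i)$. Hence
$w_2(N)=\sum D_i$ and $p_1(N)=\sum D_i^2$.

It is convenient to describe a class $z\in H^2(N,\Q)$ by five numbers
$z_1,\ldots,z_5$. They are the degrees of $z$ on the five invariant sections
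of $N\to\P^1$, but we can simply define them by the first six rows of the
following table. These rows respect the two linear relations. The last two
rows record the classes
$$x=-2D_1-D_2+3D_3-3s,\qquad y=-8D_1-D_2-5D_5-5s.$$
$$\begin{array}{c|rrrrr}
z & z_1 & z_2 & z_3 & z_4 & z_5\\ \hline
D_1 & -13 & 0 & 0 & 0 & 16\\
D_2 & 29 & 16 & 0 & 0 & 0\\
D_3 & 0 & 13 & 29 & 0 & 0\\
D_4 & 0 & 0 & -16 & -16 & 0\\
D_5 & 0 & 0 & 0 & -29 & -29\\
s & 1 & 1 & 1 & 1 & 1\\ \hline
x & -6 & 20 & 84 & -3 & -35\\
y & 70 & -21 & -5 & 140 & 12
\end{array}$$
Put $(e_1,\ldots,e_5)=(-16,29,-13,13,-13)$. Every row satisfies
$\sum e_iz_i=0$. The rows of the basis $D_1,D_2,D_3,s$ of $H^2(N,\Z)$ are
independent. So the table identifies $V=H^2(N,\Q)$ with the hyperplane
$\sum e_iz_i=0$ in $\Q^5$.

We claim that the cup product is given by
\begin{equation}
\label{product}
z\,z'z''=\frac{1}{6032}\sum_{i=1}^5 e_i\,z_iz_i'z_i'',
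\qquad\text{where } 6032=13\cdot 16\cdot 29.
\end{equation}
Indeed, the right side vanishes on multiples of $s^2$, because
$\sum e_iz_i=0$. It vanishes on multiples of $D_iD_{i+2}$, because those two
rows have disjoint supports. It takes the value 1 on $sD_1D_2$, which is the
class of a point. This proves (\ref{product}). By Poincar\'e duality, it
follows that $zz'=0$ in $H^4(N,\Q)$ if and only if $z_iz_i'$ is independent
of $i$.

Let us check that $(N,x,y)$ is admissible.

For (a), the table gives $x_iy_i=-420$ for every $i$, and so $xy=0$. The
class $t=x+y$ has coordinates $(64,-1,79,137,-23)$, and so $t^2\neq 0$.
Modulo 2, we have $t\equiv D_3+D_5$ and $D_1+D_2+D_4\equiv 0$. Hence
$t\equiv w_2(N)$.

For (b), the sums of the squares of the entries of $D_1,\ldots,D_5$ in the
five columns are $1010$, $425$, $1097$, $1097$, $1097$. By (\ref{product}),
\begin{align*}
x^3&=(3456+232000-7705152-351+557375)/6032=-1146,\\
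p_1(N)x&=(96960+246500-1097\cdot 676)/6032=-66.
\end{align*}
So $x^3$ is even, and $x^3-p_1(N)x=-1080=-45\cdot 24$.

For (c), we first show that the ring determines the five hyperplanes $z_i=0$
in $V$. This is the classical uniqueness of Sylvester's pentahedron, and we
include the short proof. For $z\in V$, consider the quadratic form
$$w\mapsto 6032\,zw^2=\sum e_iz_iw_i^2$$
on $V$. If no $z_i$ is zero, this is the restriction of a form of rank 5 to a
hyperplane, and so it has rank at least 3. If some $z_j$ is zero, then the
four $w_i$ with $i\neq j$ are coordinates on $V$, and the rank is the number
of nonzero $z_i$. So the form has rank 2 exactly when $z$ has two nonzero
coordinates. Such classes lie on ten lines, one for each edge of the complete
graph on five vertices. A set of these lines spans $V$ if and only if the
corresponding graph on the five vertices is connected. A disconnected graph
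on five vertices with at least six edges is a complete graph on four of them.
Thus the hyperplanes $z_i=0$ are the only ones which contain six of the ten
lines.

An automorphism $\varphi$ of $H^*(N,\Z)$ therefore permutes these five
hyperplanes. Each function $z_i$ maps $H^2(N,\Z)$ onto $\Z$. It follows that
$$\varphi(z)_i=c_iz_{\pi(i)}$$
for some permutation $\pi$ and signs $c_i$. The five functions $z_i$ satisfy
only one linear relation, and so $c_ie_i=\kappa e_{\pi(i)}$ for a constant
$\kappa$. Summing absolute values shows that $\kappa=\pm1$. After multiplying
$\varphi$ by $-1$ on $H^2$ if necessary, we have $\kappa=1$. Then $\varphi$
fixes $z_1$ and $z_2$, and it permutes the three functions $z_3,-z_4,z_5$.

The table shows that every integral class satisfies
$$z_3\equiv z_2\pmod{16},\qquad z_5\equiv z_1\pmod{29}.$$
Apply this to $\varphi(z)$. The first congruence rules out
$\varphi(z)_3=-z_4$, on taking $z=s$. It also rules out $\varphi(z)_3=z_5$,
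on taking $z=D_3$. The second rules out $\varphi(z)_5=-z_4$, on taking $z=s$.
So $\varphi$ is the identity.

For (d), the classes $D_i$ span $V$. So a nonzero form $\xi$ has
$\xi(D_i)\neq 0$ for some $i$. The quadrics $D_iD_{i+2}$ and $D_iD_{i+3}$
belong to $K(N)$, and their derivatives are
$$\xi(D_i)D_{i+2}+\xi(D_{i+2})D_i,\qquad \xi(D_i)D_{i+3}+\xi(D_{i+3})D_i.$$
The classes $D_i,D_{i+2},D_{i+3}$ are independent, as one sees from their
supports in the table. So these two derivatives are independent.

Now apply Lemma \ref{criterion} with $k=n-3$. Every class in $H^2(N,\Z)$ is
the class of an invariant divisor. The projective bundle of a sum of
invariant line bundles on a smooth projective toric variety is again a smooth
projective toric variety (\cite{CLS}, section 7.3). So the $X_I$ are smooth
projective toric $n$-folds, with Picard number $4+k=n+1$. They have the same
cohomology ring $R$ and the same Chern classes in $R$, and no two are homotopy
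equivalent. Finally, $-\sum h_j$ is relatively ample over $N$. Hence, if
$\omega$ is ample on $N$ and $r$ is large, the class $r\omega-\sum h_j$ is
ample on all of the finitely many $X_I$. \qed

\section{Arbitrarily many counterexamples among quasitoric 8-manifolds}

In the first two sections, the number of manifolds grows with the dimension.
For quasitoric manifolds, the dimension can be kept fixed.

\begin{theorem}
\label{many}
For every $k\geq 1$, there are $k+1$ quasitoric $8$-manifolds with isomorphic
integral cohomology rings, no two of them homotopy equivalent.
\end{theorem}

{\bf Proof. }Let $X=X_\emptyset$ and $X'=X_{\{1\}}$ be the two 8-manifolds
of Theorem \ref{cube}. They have the same cohomology ring $R$, and we orient
them by the same generator of $R^8$. Write $h=h_1$. The pair $(h,h-t)$ is
disjoint on $X$. It is not disjoint on $X'$, even after pulling back along a
certain section $M\to X'$.

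For $0\leq r\leq k$, let $Y_r$ be the oriented connected sum of $r$ copies of
$X'$ and $k-r$ copies of $X$. The cohomology ring of $Y_r$ does not depend on
$r$. Each $Y_r$ is quasitoric, because one can form connected sums at fixed
points (\cite{DJ}, 1.11). Both orientations of a summand can be realized in
this way, since we may conjugate one complex coordinate at the fixed point and
change the action by the corresponding automorphism of the torus.

Collapsing onto the $i$th summand embeds a copy $R_i$ of $R$ in
$H^*(Y_r,\Z)$. Let $W_i$ be its part of degree 2, with rational coefficients.
Then $H^2(Y_r,\Q)$ is the direct sum of the $W_i$, with $W_iW_j=0$ for
$i\neq j$. Likewise, $H^4(Y_r,\Z)$ is the direct sum of the groups $R_i^4$.
We claim that every graded automorphism $\varphi$ of $H^*(Y_r,\Z)$ permutes
the spaces $W_i$.

First, $W=H^2(X,\Q)$ cannot be written as $W'\oplus W''$ with both parts
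nonzero and $W'W''=0$. To see this, let $V=H^2(M,\Q)$, a hyperplane in the
4-dimensional space $W$. Multiplication by any class outside $V$ is injective
on $V$. One of the parts, say $W'$, contains such a class, and so
$W''\cap V=0$. Then $W''$ contains such a class too, and so $W'\cap V=0$.
Both parts therefore have dimension 1, a contradiction.

Next, let $e$ be the projection of $H^2(Y_r,\Q)$ onto $\varphi(W_l)$ along
the other spaces $\varphi(W_i)$. Then $(eu)v=(eu)(ev)=u(ev)$ for all $u$ and
$v$. Take $u\in W_i$ and $v\in W_j$ with $i\neq j$. The left side lies in
$R_j^4\otimes\Q$ and the right side in $R_i^4\otimes\Q$, so both are zero.
Thus the component of $eu$ in $W_j$ annihilates $W_j$. That component is
zero, by Poincar\'e duality and because $R$ is generated in degree 2. So $e$
preserves each $W_i$. By the previous paragraph, $e$ is 0 or the identity on
each $W_i$. Comparing dimensions, $\varphi(W_l)$ is one of the $W_i$. This
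proves the claim.

It follows that $\varphi$ permutes the subrings $R_i$. By Lemma
\ref{criterion}(2), it permutes the $k$ copies of the pair $(h,h-t)$, up to
order and signs.

A copy which belongs to a summand $X$ is disjoint on $Y_r$, since it is
pulled back from $X$. A copy which belongs to a summand $X'$ is not disjoint.
Indeed, up to diffeomorphism we can form the connected sum away from the
section $M\to X'$, and that section then gives a map $M\to Y_r$ under which
the pair pulls back to $(x,-y)$. So exactly $r$ of the $k$ pairs fail to be
disjoint on $Y_r$. A homotopy equivalence preserves this number. Hence
$Y_0,\ldots,Y_k$ have distinct homotopy types. \qed

\section{Some remaining cases of the rigidity problem}
\label{questions}

The examples above leave three natural questions open.

{\bf Question 1. }Are toric or quasitoric manifolds of real dimension 6
determined by their cohomology rings?

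By the classification of Wall and Jupp \cite{Wall, Jupp}, it would be enough
to show that every ring isomorphism between such manifolds preserves $p_1$.
Our examples give no information on this, because the isomorphisms we use
preserve all Pontryagin classes.

{\bf Question 2. }Are generalized Bott manifolds determined by their
cohomology rings?

These are the iterated projective bundles of sums of line bundles, starting
from a point. Neither of our bases $M$ and $N$ is of that form. One way to
look for a counterexample would be to find two non-isomorphic split bundles
of higher rank, with equal Chern classes, over a generalized Bott manifold.

{\bf Question 3. }In a fixed dimension, is the number of homotopy types of
smooth projective toric varieties with a given cohomology ring bounded,
independently of the ring?

Theorem \ref{toric} shows that a bound in complex dimension $n$ would have to
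be at least $2^{n-3}$. Theorem \ref{many} shows that there is no bound for
quasitoric manifolds, but its proof uses connected sums, which are not
available for toric varieties.

\end{document}
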